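\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb}
\usepackage{url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\norm}{N}

\begin{document}

\title[The random Chowla conjecture for all polynomials]
{The random Chowla conjecture for completely multiplicative signs and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the sum of a random completely multiplicative function with values $\pm1$ along a polynomial with integer coefficients is asymptotically Gaussian, in distribution and in all moments, whenever the polynomial has two roots of odd multiplicity.
The earlier result of de la Bret\`eche, Wang and Xu requires that all irreducible factors have degree at most three, or else a hypothesis on large square divisors.
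As an application, we count the tuples of polynomial values whose product is a square.
We also remove the $abc$ conjecture from a theorem of Cutter, Granville and Tucker on quadratic fields generated by polynomial values.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

\subsection{Statement of the main results}\label{sec:1.1}
Let $f(p)$, with $p$ running over the primes, be independent random variables taking the values $1$ and $-1$ with probability $1/2$ each.
The completely multiplicative function $f$ with these values at the primes is called the \textit{extended Rademacher} random multiplicative function.
It is the standard model for the Liouville function $\lambda$.
Chowla \cite{Chowla} conjectured that
\begin{align*}
\sum_{n \leq x} \lambda(P(n))=o(x)
\end{align*}
for every $P(t) \in \mathbb{Z}[t]$ which is not a constant multiple of a square.
The random Chowla conjecture predicts that the corresponding sum of a random multiplicative function has a Gaussian limit, unless $P$ is essentially linear.

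The question goes back to Najnudel \cite{Najnudel}.
In the Steinhaus model, where $f(p)$ is uniform on the unit circle, it was settled by Klurman, Shkredov and Xu \cite{KSX}, and Wang and Xu \cite{WangXu} computed the moments.
In the Rademacher model $\mu^2f$, only the squarefree values of $P$ contribute.
Here Chinis and Shala \cite{ChinisShala} treated quadratic polynomials and products of linear polynomials.
De la Bret\`eche, Wang and Xu \cite{BWX} and Pylaiev \cite{Pylaiev} extended this to all non-linear $P$ having a positive proportion of squarefree values, and Pylaiev also computed the moments.

For $f$ itself, a Gaussian limit was predicted in \cite[Section 1.4]{ChinisShala}.
In this model even the variance is hard to evaluate, because $f(P(m))=f(P(n))$ whenever $P(m)P(n)$ is a square.
De la Bret\`eche, Wang and Xu \cite{BWX} obtained the central limit theorem for non-linear $P$ without repeated roots under the hypothesis that
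\begin{align}\label{eq:sieve}
\#\left\{n \leq x ~\middle|~ \text{$b^2 \mid P(n)$ for some $b>\sqrt{x}$}\right\}
\ll x^{1-\delta}
\end{align}
for some $\delta>0$.
They verified \eqref{eq:sieve} when every irreducible factor of $P$ has degree at most three.
The hypothesis implies that the squarefree values of $P$ have the expected density.
That consequence has recently been announced for irreducible quartics \cite{OpenAI}, but it is an open problem in general.
Our main result has no restriction on the degree and needs no hypothesis on square divisors.

\begin{theorem}\label{thm:1.1}
Let $P(t) \in \mathbb{Z}[t]$ have at least two distinct complex roots of odd multiplicity, and suppose that $P(n)>0$ for all $n \in \mathbb{Z}_{\geq1}$.
Let $f$ be the extended Rademacher random multiplicative function.
Then, as $x \to\infty$,
\begin{align*}
\frac{1}{\sqrt{x}} \sum_{n \leq x} f(P(n))
\end{align*}
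converges in distribution to a standard Gaussian variable, and its moments converge to those of that variable.
More generally, the same holds for $|\mathcal{N}|^{-1/2}\sum_{n \in \mathcal{N}} f(P(n))$, where $\mathcal{N}=\mathcal{N}(x)$ is any subset of $\mathbb{Z} \cap [1,x]$ with $|\mathcal{N}| \gg x$.
\end{theorem}

Positivity can always be arranged by passing to $\pm P(t+t_0)$.
The condition on the roots is necessary.
If $P$ has no root of odd multiplicity, then all the summands are equal, and if it has exactly one, then the second moment of the sum has order $x\log{x}$.
The arithmetic input for Theorem \ref{thm:1.1} is the following estimate.

\begin{theorem}\label{thm:1.2}
Let $P(t)$ be as in Theorem \ref{thm:1.1}, and fix $c \in \mathbb{Z}_{\geq1}$.
Then the number of pairs of distinct integers $m,n$ in $[1,x]$ such that $cP(m)P(n)$ is a square is $o(x)$ as $x \to\infty$.
\end{theorem}

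We do not obtain a power saving here, in contrast to the cases treated in \cite{BWX}.

The plan of the proof is described in Section \ref{sec:2}.
Its two main ingredients are established in Sections \ref{sec:3} and \ref{sec:4}.
We combine them in Section \ref{sec:5} to prove Theorem \ref{thm:1.2}, and we deduce Theorem \ref{thm:1.1} in Section \ref{sec:6}.

\subsection{Square products of polynomial values}\label{sec:1.2}
For $k \in \mathbb{Z}_{\geq1}$, put
\begin{align*}
T_k(x)
= \#\left\{(n_1,\ldots,n_k) \in (\mathbb{Z} \cap [1,x])^k ~\middle|~ \text{$P(n_1) \cdots P(n_k)$ is a square}\right\}.
\end{align*}
If $k$ is even, then the tuples whose entries are equal in pairs contribute $(1+o(1))(k-1)!!\,x^{k/2}$.
Pylaiev \cite{Pylaiev} showed that the other tuples are negligible provided that all $P(n_i)$ are required to be squarefree.
Without this requirement, the asymptotic formula was proved in \cite{BWX} for $k=2$ when the irreducible factors of $P$ have degree at most three, and for $k=4$ when $P$ is quadratic.
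The case $k=4$ for $\deg{P} \geq3$ was left open there, as were the higher moments even for $\deg{P}=2$.
Theorem \ref{thm:1.1} gives the asymptotic formula in all these cases.

\begin{corollary}\label{cor:1.3}
Let $P(t)$ be as in Theorem \ref{thm:1.1}, and fix $k \in \mathbb{Z}_{\geq1}$.
As $x \to\infty$, we have $T_k(x) \sim (k-1)!!\,x^{k/2}$ if $k$ is even, and $T_k(x)=o(x^{k/2})$ if $k$ is odd.
\end{corollary}

\subsection{Quadratic fields generated by polynomial values}\label{sec:1.3}
Let $P(t) \in \mathbb{Z}[t]$ have no repeated roots, and write $F_P(x)$ for the number of distinct fields $\mathbb{Q}(\sqrt{P(n)})$ with $1 \leq n \leq x$.
Cutter, Granville and Tucker \cite{CGT} proved that $F_P(x) \sim x$ if $\deg{P}=2$, and they derived the same formula in higher degree from the $abc$ conjecture.
For general $P$, the work of Dvornicich and Zannier \cite{DZ} gives $F_P(x) \gg x/\log{x}$ unconditionally, and Bilu and Luca \cite{BiluLuca} improved this to $F_P(x) \gg x/(\log{x})^{1-\eta}$ for some $\eta>0$.
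From Theorem \ref{thm:1.2} we obtain the following result.

\begin{corollary}\label{cor:1.4}
If $P(t) \in \mathbb{Z}[t]$ has degree at least two and no repeated roots, then $F_P(x) \sim x$ as $x \to\infty$.
\end{corollary}

\section{Strategy and preliminary estimates}\label{sec:2}
Write $P=P_0P_1^2$ with $P_0,P_1 \in \mathbb{Z}[t]$, where $P_0$ has no repeated roots.
Neither theorem changes if $P$ is replaced by $P_0$.
Thus we assume from now on that $P$ has degree $d \geq2$, leading coefficient $c_0>0$, and no repeated roots.
Implied constants may depend on $P$ and on an arbitrarily small number $\epsilon>0$, and $x$ is always sufficiently large.
We write $(a,b)$ for the greatest common divisor, $[u]$ for the integer part, and $\omega(q)$ for the number of distinct prime factors of $q$.

For a nonzero integer $m$, let $\core(m)$ be the product of the primes dividing $m$ to an odd power.
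We put
\begin{align*}
a(n)=\core(P(n)),
\end{align*}
so that $f(P(n))=f(a(n))$.
One expects $a(n)$ to be about $x^d$ for most $n \leq x$.
We use only the much weaker fact, proved in Section \ref{sec:3}, that $a(n)$ usually exceeds $x^{1+\delta}$.

Suppose that $cP(m)P(n)$ is a square.
Then the pair $(n,m)$ has two properties.
First, modulo a prime ideal above any large prime factor of $a(n)$, it is congruent to a pair of roots of $P$.
Second, modulo a suitable fixed integer, it lies in a set of residue classes of arbitrarily small density.
The second property allows us to pass a curve of unusually low degree through all such pairs.
If there are many pairs, then the first property forces every such curve of small height through a certain algebraic point and its translates.
In Section \ref{sec:4} we show that this happens only in a degenerate case.
This leads to Theorem \ref{thm:1.2}, and a martingale argument then yields Theorem \ref{thm:1.1}.

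We now record three known estimates.
The number of roots of $P$ modulo a prime power is bounded by a constant $\Gamma=\Gamma(P) \geq 2$; see \cite{Huxley}.
Hence, for every $q \geq 1$,
\begin{align}\label{eq:cong}
\#\left\{n \leq x ~\middle|~ q \text{ divides } P(n)\right\}
\leq \Gamma^{\omega(q)} \left\lceil \frac{x}{q} \right\rceil.
\end{align}

\begin{lemma}\label{lem:2.1}
Let $Q(t) \in \mathbb{Z}[t]$ have degree at least two and no repeated roots.
Uniformly in $a$, there are $O_Q(x^\epsilon)$ integers $n$ with $|n| \leq x$, $Q(n) \neq 0$ and $\core(Q(n))=a$.
\end{lemma}

\begin{proof}
We may assume that $a \ll x^{\deg{Q}}$.
If $\deg{Q} \geq3$, then a theorem of Evertse and Silverman \cite[Theorem 1(b)]{ES} shows that each of the curves $z^2=\pm aQ(t)$ has at most $C_Q^{1+\omega(a)}$ integral points; see also \cite[Section 3]{BWX}.
This suffices.

If $Q(t)=q_0t^2+q_1t+q_2$ and $Q(n)=\pm ab^2$, then $(2q_0n+q_1)^2 \mp 4q_0ab^2=\disc(Q)$.
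There are $O(1)$ solutions when $\pm q_0a$ is a square.
Otherwise the integers of norm $\disc(Q)$ in $\mathbb{Q}(\sqrt{\pm q_0a})$ generate $O(1)$ different ideals, and each of these has $O(\log{x})$ generators whose conjugates are $O(x)$.
\end{proof}

\begin{lemma}\label{lem:2.2}
Let $2 \leq H \leq x$.
Let $G(t,b) \in \mathbb{Z}[t,b]$ be irreducible over $\mathbb{Q}$, of degree at most $D$, and not a constant multiple of $b-g(t)$ for any $g \in \mathbb{Q}[t]$.
Then the number of integers $t \in [0,H]$ such that $G(t,b)=0$ for some integer $b$ with $|b| \leq x$ is
\begin{align*}
\ll_D x^\epsilon H^{\log{x}/\log(Hx)}.
\end{align*}
\end{lemma}

\begin{proof}
We may assume that $G$ is primitive, involves $b$, and has more than $D^2$ integral zeros in the box.
By B\'ezout's theorem, $G$ is then absolutely irreducible and is determined up to sign by these zeros, so its coefficients are $x^{O_D(1)}$.
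For such $G$, Heath-Brown \cite[Theorem 15]{HB1} proved that the number of zeros in the box is $O_D(x^\epsilon\exp(\log{H}\log{x}/\log{T_G}))$, where $T_G$ is the maximum of $H^ix^j$ over the monomials $t^ib^j$ of $G$.
One of these monomials is divisible by $b^2$ or by $tb$, and so $T_G \geq Hx$.
\end{proof}

\section{Squarefree parts of polynomial values}\label{sec:3}
The next result is false for linear polynomials, and it is the source of the Gaussian behavior.
In its proof we factorize in a number field and construct a bilinear auxiliary form, a device due to Heath-Brown \cite{HB2} and Reuss \cite{Reuss}.
We apply it along short segments in the ring of integers.

\begin{proposition}\label{prop:3.1}
There exists $\delta=\delta(P) \in (0,1)$ such that
\begin{align*}
\#\left\{n \leq x ~\middle|~ a(n) \leq x^{1+\delta}\right\} \ll x^{1-\delta}.
\end{align*}
\end{proposition}

\begin{proof}
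Put $\delta_0=1/(300d^2)$.
We show that $O(x^{1-\delta_0})$ integers $n \in (x/2,x]$ satisfy $a(n) \leq x^{1+\delta_0}$.
The result then follows with $\delta=\delta_0/3$, by discarding $n \leq x^{1-\delta}$ and summing over dyadic intervals.

If $Q$ is a non-constant irreducible factor of $P$, then $\core(Q(n))>x^{3/4}$ for all but $O(x^{7/8})$ integers $n \leq x$.
This follows from Lemma \ref{lem:2.1} if $\deg{Q} \geq2$, and from $\sum_{a \leq x^{3/4}}\sqrt{x/a} \ll x^{7/8}$ if $Q$ is linear.
Apart from finitely many primes, no prime divides two distinct irreducible factors at the same $n$.
Thus, if $P$ is reducible over $\mathbb{Q}$, then $a(n) \gg x^{3/2}$ with $O(x^{7/8})$ exceptions.
If $P$ is an irreducible quadratic and $x^{3/4}<a(n) \leq x^{5/4}$, then $b^2 \mid P(n)$ for some $b$ with $x^{3/8} \ll b \ll x^{5/8}$.
By \eqref{eq:cong}, this holds for $O(x^{5/8+\epsilon})$ integers $n$.

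Now let $P$ be irreducible of degree $d \geq3$.
By Lemma \ref{lem:2.1}, we may ignore those $n$ with $a(n) \leq x^{9/10}$.
It is therefore enough to prove, for $x^{9/10} \leq T^d \leq x^{1+\delta_0}$, that
\begin{align}\label{eq:dyadic}
\#\left\{x/2<n \leq x ~\middle|~ T^d<a(n) \leq 2T^d\right\}
\ll x^\epsilon T^d H^{-1/(10d+1)},
\end{align}
where $H=x^{1/(10d)}$.
Indeed, $1/(10d(10d+1))>2\delta_0$.

Let $\alpha$ be a root of $P$ and $K=\mathbb{Q}(\alpha)$.
The conjugates of an element of $K$ are indicated by the subscripts $1,\ldots,d$.
For $n$ counted in \eqref{eq:dyadic}, factorize the integral ideal $(c_0(n-\alpha))$ as $\mathfrak{a}\mathfrak{b}^2$ with $\mathfrak{a}$ squarefree.
If $p \mid P(n)$ and $p \nmid c_0\disc(P)$, then exactly one prime ideal above $p$ divides this ideal.
It has norm $p$, and its exponent equals that of $p$ in $P(n)$.
Hence $\norm(\mathfrak{a}) \asymp T^d$.
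Choose $\mathfrak{c}$ from a fixed set of integral representatives of the ideal classes so that $\mathfrak{b}\mathfrak{c}=(B)$ is principal.
Let $h$ be a fixed positive integer divisible by all the ideals $c_0\mathfrak{c}^2$.
After multiplying $B$ by a suitable unit, we obtain $A,B \in \mathcal{O}_K$ with
\begin{align}\label{eq:factor}
h(n-\alpha)=AB^2,
\qquad |A_i| \asymp T,
\qquad |B_i| \asymp \sqrt{x/T}.
\end{align}
Taking norms, we see that $A$ determines $a(n)$.
By Lemma \ref{lem:2.1}, each $A$ thus arises from $O(x^\epsilon)$ integers $n$.

Since $\mathcal{O}_K$ has an integral basis containing $1$, the elements $A$ that occur are covered by $O(T^d/H)$ segments $\{A'+t \mid t \in \mathbb{Z} \cap [0,H]\}$.
We may suppose that $A'$ itself occurs, so that $|A'_i| \asymp T$.
Fix one segment.
To prove \eqref{eq:dyadic}, we have to show that only $O(x^\epsilon H^{10d/(10d+1)})$ values of $t$ occur.

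By \eqref{eq:factor}, we have
\begin{align*}
B_i=\pm\sqrt{hn}\,(A'_i)^{-1/2}(1+t/A'_i)^{-1/2}\left(1+O(1/x)\right).
\end{align*}
We sort the solutions $(t,B,n)$ into $2^d$ classes according to the signs, and we fix one class.
Put $\varrho=x^{-4/(5d)}$, so that $t/T \leq \varrho$ and $1/x \leq \varrho^d$.
By Taylor's theorem, there are vectors $v_0,\ldots,v_{d-1} \in \mathbb{C}^{2d}$ of length $O(1)$, the same for the whole class, such that
\begin{align*}
\left(B_1,\ldots,B_d,\frac{t}{T}B_1,\ldots,\frac{t}{T}B_d\right)
=\sqrt{\frac{hn}{T}}\left(\sum_{j=0}^{d-1}\left(\frac{t}{T}\right)^jv_j+O(\varrho^d)\right).
\end{align*}
Take any $2d$ solutions in the class, and let $\Delta$ be the determinant with rows $(B_1,\ldots,B_d,tB_1,\ldots,tB_d)$.
When $\Delta$ is expanded by multilinearity, each $v_j$ appears at most once in a nonzero term.
Hence
\begin{align*}
\Delta \ll T^d\left(\frac{x}{T}\right)^d\varrho^{d(d-1)/2+d^2}=x^{(2-d)/5}.
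\end{align*}
On the other hand, $\Delta$ is an integer multiple of the discriminant of $K$.
Thus $\Delta=0$.
It follows that all solutions in the class satisfy one relation
\begin{align}\label{eq:bilinear}
\sum_{i=1}^{d}(u_i+u'_it)B_i=0
\end{align}
whose complex coefficients $u_i,u'_i$ are not all zero.

Regard $t,B_1,\ldots,B_d$ as complex variables for the moment.
Let $W$ be the algebraic set defined by \eqref{eq:bilinear} and by the condition that $(A'_i+t)B_i^2+h\alpha_i$ is independent of $i$.
Call this common value $hw$.
We exclude the values $t=-A'_i$, as well as the value of $t$, if there is one, at which all $u_i+u'_it$ vanish.
Over any other $t$ the fiber of $W$ is finite.
Indeed, $w$ is a zero of the polynomial
\begin{align*}
\prod_{\pm}\ \sum_{i=1}^{d}\pm\frac{u_i+u'_it}{\sqrt{A'_i+t}}\sqrt{w-\alpha_i},
\end{align*}
where the product is over all $2^d$ choices of signs, and this polynomial is nonzero because the functions $\sqrt{w-\alpha_i}$ are linearly independent over $\mathbb{C}$.
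Hence, outside the excluded fibers, $W$ is contained in an algebraic set of dimension at most one, whose degree is $O(1)$ by B\'ezout's theorem.

Let $b_1,\ldots,b_d \in \mathbb{Z}$ be the coordinates of $B$ in a fixed integral basis.
They are linear forms in $B_1,\ldots,B_d$, and $|b_j| \leq x$.
By projecting $W$, we find for each $j$ a nonzero polynomial $G_j$ of degree $O(1)$ with $G_j(t,b_j)=0$ throughout the class.
We may take $G_j$ to have integer coefficients, since it is only required to vanish at integer points.
Apply Lemma \ref{lem:2.2} to the irreducible factors of $G_1,\ldots,G_d$.
Apart from $O(x^\epsilon H^{10d/(10d+1)})$ values of $t$, every solution has $B=B(t)$ for one of $O(1)$ polynomials $B(t) \in K[t]$ of degree $O(1)$.

Consider one such polynomial which gives at least one solution, and put
\begin{align*}
\Phi(t)=(A'+t)B(t)^2+h\alpha.
\end{align*}
At a solution, $\Phi(t)=hn$ is rational.
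This happens for $O(1)$ integers $t$ unless $\Phi \in \mathbb{Q}[t]$, so it remains to rule out the latter case.
In that case $\Phi(t)-h\alpha_i=(A'_i+t)B_i(t)^2$ for every $i$.
The polynomials $B_i(t)$ are then pairwise coprime, and they all divide the derivative of $\Phi$, which is nonzero and has degree $2\deg{B}$.
Since $d \geq3$, the polynomial $B$ is constant.
Now $B^2$ is the leading coefficient of $\Phi$, so it is a rational integer, and $B^2(A'_1-A'_2)=h(\alpha_2-\alpha_1)$.
Thus $B^2$ divides a fixed nonzero algebraic integer and is bounded.
This contradicts \eqref{eq:factor}, since $x/T \geq x^{1/2}$.
\end{proof}

We fix $\delta$ as in Proposition \ref{prop:3.1}, and put
\begin{align*}
\mathcal{A}=\left\{n \leq x ~\middle|~ a(n)>x^{1+\delta}\right\}.
\end{align*}
For $n \in \mathcal{A}$, let $p_1(n)>p_2(n)>\cdots$ be the prime factors of $a(n)$.
Let $k(n)$ be the least $k$ with $p_1(n) \cdots p_k(n)>x^{1+\delta/2}$, and put $p_*(n)=p_{k(n)}(n)$.
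Finally, we define
\begin{align*}
\nu(n)=\#\left\{m \leq x ~\middle|~ (a(m),a(n)) \geq a(n)x^{-\delta/2}\right\}.
\end{align*}
The proof of the following lemma combines a splitting of the prime factors in the manner of Erd\H{o}s \cite{Erdos} with an iterated form of Chebyshev's argument.
Such iterations were used by Timofeev \cite{Timofeev} and Mine \cite{Mine} to count smooth values of polynomials.

\begin{lemma}\label{lem:3.2}
For every fixed $C>0$, we have
\begin{align}\label{eq:smooth}
\#\left\{n \in \mathcal{A} ~\middle|~ p_*(n) \leq x^{1/u}\right\} \ll_C xe^{-Cu}
\end{align}
uniformly in $u>0$.
Moreover, for every $\mathcal{B} \subset \mathcal{A}$, we have
\begin{align}\label{eq:nu}
\sum_{n \in \mathcal{B}}\nu(n) \ll \sqrt{x|\mathcal{B}|}.
\end{align}
\end{lemma}

\begin{proof}
Put $z=x^{1/u}$ and $j=[\delta u/4]$.
We may assume that $z \geq2$ and $j \geq1$.
If $n$ is counted in \eqref{eq:smooth}, then the prime factors of $a(n)$ not exceeding $z$ have product greater than $x^{\delta/2} \geq z^{2j}$.
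Choosing such primes one at a time, we obtain
\begin{align*}
\sum_{\substack{\ell_1,\ldots,\ell_j \leq z \text{ distinct primes} \\ \ell_1\cdots\ell_j \mid P(n)}}
(\log{\ell_1})\cdots(\log{\ell_j})
\geq (j\log{z})^j.
\end{align*}
We sum over $n$ and apply \eqref{eq:cong}, noting that $z^j \leq x$.
The left-hand side of \eqref{eq:smooth} is then at most
\begin{align*}
2x\left(\frac{\Gamma}{j\log{z}}\sum_{\ell \leq z}\frac{\log{\ell}}{\ell}\right)^j
\leq 2x\left(\frac{O(1)}{j}\right)^j,
\end{align*}
where $\ell$ runs over primes.
This proves \eqref{eq:smooth}.

Let $k=k(n)$.
If $m$ is counted by $\nu(n)$, then those of $p_1(n),\ldots,p_k(n)$ which divide $P(m)$ have product greater than $x$.
Summing \eqref{eq:cong} over the possible sets of these primes gives $\nu(n) \leq (\Gamma+1)^k$.
If $k \geq2$, then $p_*(n)^{k-1} \leq x^2$.
Hence \eqref{eq:smooth}, with $u=(k-1)/2$ and $C$ large, yields $\sum_{n \in \mathcal{A}}\nu(n)^2 \ll x$.
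Now \eqref{eq:nu} follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{An interpolation argument}\label{sec:4}
This section is independent of $P$.
Its goal is Proposition \ref{prop:4.3}, for which we need two geometric lemmas.
The first is a bound in the spirit of Jarn\'ik \cite{Jarnik}, with explicit dependence on the degree.

\begin{lemma}\label{lem:4.1}
An irreducible curve $\mathcal{C} \subset \mathbb{C}^2$ of degree $k$, where $2 \leq k \leq y$, contains $O(k^{4/3}y^{2/3})$ points of $\mathbb{Z}^2 \cap [0,2y]^2$.
The implied constant is absolute.
\end{lemma}

\begin{proof}
If $\mathcal{C}$ differs from its complex conjugate, then it has at most $k^2$ real points, which suffices.
Otherwise, put $R=(y/k)^{1/3}$, and cover $[0,2y]^2$ by a grid of closed square cells of side $R$.
Each of the $O(y/R)$ grid lines meets $\mathcal{C}$ in at most $k$ points.
A cell which meets $\mathcal{C}$, but whose boundary does not, contains a connected component of the real locus of $\mathcal{C}$.
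There are $O(k^2)$ such components \cite{Milnor}.
Thus $\mathcal{C}$ meets $O(ky/R+k^2)$ cells.

Mark one integer point of $\mathcal{C}$ in each cell which contains one.
Every unmarked integer point lies on $\mathcal{C} \cap (\mathcal{C}+v)$ for some nonzero $v \in \mathbb{Z}^2 \cap [-R,R]^2$.
We have $\mathcal{C}+v \neq \mathcal{C}$ because $\mathcal{C}$ contains no line, so this intersection has at most $k^2$ points.
The total number of points is therefore $O(ky/R+k^2R^2)$, as required.
\end{proof}

The second lemma rests on the principle that points which fail to impose independent conditions must accumulate on a curve of low degree.
A sharp form of this principle is due to Ellia and Peskine \cite{EP}.
We give a direct proof of what we need, using only the following classical fact; see \cite{EGH}.
If two plane curves of degrees $k$ and $b$ have no common component, then their common points impose independent conditions on the polynomials of degree at most $k+b-2$.

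\begin{lemma}\label{lem:4.2}
For every $\sigma \in (0,1)$, there exists $\kappa_0>0$ such that the following holds for all sufficiently large $y$.
Let $E \subset \mathbb{Z}^2 \cap [0,2y]^2$ satisfy $|E| \leq \kappa_0y^2$.
Let $z \in \mathbb{C}^2 \setminus E$, and suppose that every line through $z$ contains fewer than $\sigma y/8$ points of $E$.
Then some polynomial of degree at most $\sigma y$ vanishes on $E$ but not at $z$.
\end{lemma}

\begin{proof}
As long as some line contains at least $\sigma y/8$ of the remaining points of $E$, we remove those points.
This uses at most $8\kappa_0y/\sigma \leq \sigma y/2$ lines if $\kappa_0$ is small, and none of them contains $z$.
Let $E_0$ be the set that remains, and put $n=[\sigma y/2]$.
It suffices to find a polynomial of degree at most $n$ which vanishes on $E_0$ but not at $z$.
Suppose that there is none.

We call a non-empty finite set $Y$ \textit{$m$-dependent} if there are nonzero complex numbers $w_s$, $s \in Y$, such that $\sum_{s \in Y}w_sF(s)=0$ for all polynomials $F$ of degree at most $m$.
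By our supposition, $E_0 \cup \{z\}$ has an $n$-dependent subset.
For non-empty $Y \subset E_0 \cup \{z\}$, let $k(Y)$ be the least degree of a nonzero polynomial vanishing on $Y$.
Counting coefficients gives
\begin{align*}
1 \leq k(Y) \leq k_0,
\quad\text{where}\quad
k_0=\left[\sqrt{2(|E|+1)}\right] \leq 2\sqrt{\kappa_0}\,y.
\end{align*}
We take $\kappa_0$ so small that $n-3k_0 \geq \sigma y/4$.
Among the subsets $Y$ which are $(n-k_0+k(Y))$-dependent, choose one for which $k=k(Y)$ is least.
Let $G$ be a polynomial of degree $k$ vanishing on $Y$.

We claim that $G$ is irreducible.
Suppose that $G=G_1G_2$ with non-constant factors.
The set $Y'=\{s \in Y \mid G_2(s) \neq 0\}$ is non-empty by the definition of $k(Y)$.
Since $G_1$ vanishes on it, $k(Y') \leq k-\deg{G_2}$.
The weights $w_sG_2(s)$ show that $Y'$ is $(n-k_0+k-\deg{G_2})$-dependent, and hence $(n-k_0+k(Y'))$-dependent.
This contradicts the choice of $Y$.

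Put $b=n-2k_0$.
Since $Y$ is $(n-k_0)$-dependent and $k+b-2 \leq n-k_0$, the fact recalled above shows that every polynomial of degree at most $b$ vanishing on $Y$ is divisible by $G$.
Therefore
\begin{align*}
|Y| \geq \binom{b+2}{2}-\binom{b-k+2}{2} \geq k(b-k) \geq \frac{\sigma}{4}ky.
\end{align*}
If $k=1$, this contradicts the construction of $E_0$.
If $k \geq2$, then Lemma \ref{lem:4.1} gives $|Y| \ll ky(k_0/y)^{1/3} \ll \kappa_0^{1/6}ky$.
This is again a contradiction when $\kappa_0$ is small enough in terms of $\sigma$.
\end{proof}

Lemma \ref{lem:4.2} says nothing about the size of the coefficients.
We recover this information by working with the binomial polynomials, as Fel'dman \cite{Feldman} did for linear forms in logarithms.
On the integer points of $[0,2y]^2$ they have size $e^{O(y)}$, whereas monomials of comparable degree have size $y^{O(y)}$.
The factor $\log{y}$ saved in the exponent decides the proof.

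\begin{proposition}\label{prop:4.3}
Let $L \subset \mathbb{C}$ be a number field, $C \geq1$ and $\theta \in (0,1)$.
There exist $\kappa>0$ and $H \geq 1$, depending only on $L$, $C$ and $\theta$, such that the following holds for every $M \in \mathbb{Z}_{\geq1}$ and every $y \geq y_0(L,C,\theta,M)$.

Let $\xi=(\gamma_1/q,\gamma_2/q)$, where $q \in \mathbb{Z}_{\geq1}$ and $\gamma_1,\gamma_2 \in \mathcal{O}_L$, and suppose that $q$ and all conjugates of $\gamma_1,\gamma_2$ have absolute value at most $y^C$.
Let $\mathcal{S} \subset \mathbb{Z}^2 \cap [0,y]^2$ satisfy $|\mathcal{S}| \geq \theta y$ and the following conditions.
\begin{itemize}
\item[$(\mathrm{i})$]
The image of $\mathcal{S}$ in $(\mathbb{Z}/M\mathbb{Z})^2$ has at most $\kappa M^2$ elements.
\item[$(\mathrm{ii})$]
For each $s \in \mathcal{S}$ there is a prime ideal $\mathfrak{p}_s$ of $L$ dividing both $qs_1-\gamma_1$ and $qs_2-\gamma_2$.
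The rational primes $p_s$ below the $\mathfrak{p}_s$ are distinct and do not divide $q$.
\end{itemize}
Then there exist $s \in \mathcal{S}$ and integers $h_1,h_2$ with $0<\max\{|h_1|,|h_2|\} \leq H$ such that
\begin{align*}
h_1(s_1-\xi_1)+h_2(s_2-\xi_2)=0.
\end{align*}
\end{proposition}

\begin{proof}
We put
\begin{align*}
\sigma=\frac{\theta}{12(2C+3)[L:\mathbb{Q}]},
\qquad \kappa=\frac{\kappa_0}{9},
\qquad H=\frac{32}{\sigma},
\end{align*}
where $\kappa_0$ is given by Lemma \ref{lem:4.2}.
Let $E$ be the set of points of $\mathbb{Z}^2 \cap [0,2y]^2$ which are congruent modulo $M$ to a point of $\mathcal{S}$.
Then $|E| \leq \kappa M^2(2y/M+1)^2 \leq \kappa_0y^2$.
We also put
\begin{align*}
D=[3\sigma y],
\qquad J=[\sigma y/M],
\qquad V=\{0,M,\ldots,(J-1)M\}^2.
\end{align*}
Note that $\mathcal{S}+V \subset E$.

Suppose first that, for some $v \in V$, the point $\xi+v$ belongs to $E$ or lies on a line containing at least $\sigma y/8$ points of $E$.
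A line of the latter kind has a primitive direction vector with entries at most $H$ in absolute value.
In either case, there are $w \in E$ and integers $h_1,h_2$ with $0<\max\{|h_1|,|h_2|\} \leq H$ such that
\begin{align*}
\ell(X)=h_1(X_1+v_1-w_1)+h_2(X_2+v_2-w_2)
\end{align*}
vanishes at $\xi$.
For $s \in \mathcal{S}$, the integer $\ell(s)=\ell(s)-\ell(\xi)$ is divisible by $p_s$ by $(\mathrm{ii})$, and $|\ell(s)| \leq 6Hy$.
There are fewer than $\theta y$ primes up to $6Hy$.
Hence $\ell(s)=0$ for some $s \in \mathcal{S}$, which is the desired conclusion.

It remains to derive a contradiction in the opposite case.
In this case Lemma \ref{lem:4.2} gives, for each $v \in V$, a polynomial of degree at most $\sigma y$ which vanishes on $E$ but not at $\xi+v$.
After multiplying it by $2(J-1)$ linear factors, we may assume that it also vanishes at all other points of the grid $\xi+V$.
Let $I$ be the complex vector space of polynomials of degree at most $D$ vanishing on $E$.
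We have shown that the evaluation map
\begin{align}\label{eq:onto}
I \longrightarrow \mathbb{C}^V,
\qquad F \longmapsto (F(\xi+v))_{v \in V},
\end{align}
is surjective.

Write the polynomials of degree at most $D$ in the form
\begin{align*}
F(X)=\sum_{i+j \leq D}c_{ij}\binom{X_1}{i}\binom{X_2}{j},
\end{align*}
and let $\|F\|$ be the Euclidean norm of $(c_{ij})$.
There are at most $y^2$ coefficients.
The elements of $I$ with all $c_{ij} \in \mathbb{Z}$ form a lattice $\Lambda$ which spans $I$.
It is cut out by at most $y^2$ independent linear equations $F(w)=0$ with $w \in E$, whose coefficients are integers between $0$ and $2^{4y}$.
The determinant of $\Lambda$ is at most the product of the Euclidean lengths of these equations, and hence at most $e^{3y^3}$.
By Minkowski's second theorem, $I$ has a basis $F_1,\ldots,F_r \in \Lambda$ with
\begin{align*}
\|F_1\|\cdots\|F_r\| \leq r^{r/2}\det{\Lambda} \leq e^{4y^3}.
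\end{align*}
Each factor is at least $1$.
The number of indices $i$ with $\|F_i\|>y^D$ is therefore at most $4y^3/(D\log{y})$, which is less than $J^2$ for large $y$.
But \eqref{eq:onto} is surjective, so at least $J^2$ of the $F_i$ do not vanish identically on $\xi+V$.
Consequently there exist $F \in \Lambda$ and $v \in V$ with
\begin{align*}
\|F\| \leq y^D
\quad\text{and}\quad
F(\xi+v) \neq 0.
\end{align*}

The polynomial $q^DD!\,F(X/q)$ has integer coefficients.
Thus $\Theta=q^DD!\,F(\xi+v)$ is a nonzero element of $\mathcal{O}_L$.
Since $|\binom{w}{i}| \leq \max\{1,|w|\}^i$ for $w \in \mathbb{C}$, every conjugate of $\Theta$ has absolute value at most
\begin{align*}
y^{CD} \cdot y^D \cdot y^2y^D(2y^C)^D \leq y^{(2C+3)D}.
\end{align*}
By the choice of $\sigma$, we obtain $|\norm(\Theta)| \leq y^{\theta y/4}$.
On the other hand, for each $s \in \mathcal{S}$ we have $s+v \in E$, so $(\mathrm{ii})$ gives
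\begin{align*}
\Theta \equiv q^DD!\,F(s+v)=0 \pmod{\mathfrak{p}_s}.
\end{align*}
Hence $|\norm(\Theta)| \geq \prod_{s \in \mathcal{S}}p_s \geq |\mathcal{S}|!>y^{\theta y/2}$, and we have reached a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:1.2} and its corollary}\label{sec:5}
Proposition \ref{prop:4.3} requires many distinct primes, whereas all prime factors of $a(n)$ may be much smaller than $x$.
We get around this by passing to arithmetic progressions whose length is less than one of these prime factors.
This is possible because $a(n)>x$.

\begin{proof}[Proof of Theorem \ref{thm:1.2}]
We may assume that $c$ is squarefree.
Call $(n,m)$ a \textit{solution} if $m,n \leq x$ are distinct and $cP(m)P(n)$ is a square, that is, $a(m)a(n)=c\,(a(m),a(n))^2$.
By Proposition \ref{prop:3.1} and Lemma \ref{lem:2.1}, there are $o(x)$ solutions with $n \notin \mathcal{A}$.
Each $n \in \mathcal{A}$ occurs in at most $\nu(n)$ solutions $(n,m)$, since $c \leq x^{\delta/2}$.

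Fix $\tau,\eta,\theta \in (0,1)$.
We call a squarefree integer $q \geq1$ \textit{rough} if all its prime factors exceed $x^\tau$.
Mertens' theorem gives
\begin{align}\label{eq:rough}
\sum_{\substack{q \leq x \\ \text{$q$ rough}}}\frac{\Gamma^{2\omega(q)}}{q} \ll_\tau 1
\quad\text{and}\quad
\sum_{\substack{x^{1-\eta}<q \leq x \\ \text{$q$ rough}}}\frac{\Gamma^{\omega(q)}}{q} \ll_\tau \eta
\end{align}
for large $x$.
For the second bound, write $q=q'p$ and note that $\sum 1/p \leq \eta/\tau+o(1)$ when $p>x^\tau$ runs over the primes in any interval $(X,Xx^\eta]$.
Let $\mathcal{B}$ be the set of $n \in \mathcal{A}$ such that $p_*(n) \leq x^\tau$ or $P(n)$ has a rough divisor in $(x^{1-\eta},x]$.
By \eqref{eq:cong}, \eqref{eq:smooth} and \eqref{eq:rough}, we have $|\mathcal{B}| \ll (e^{-1/\tau}+O_\tau(\eta))x$.
Hence \eqref{eq:nu} shows that the number of solutions with $n \in \mathcal{B}$ is
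\begin{align}\label{eq:first}
\ll \left(e^{-1/\tau}+O_\tau(\eta)\right)^{1/2}x.
\end{align}

Let $L$ be the splitting field of $P$, and let $\kappa$ and $H$ be given by Proposition \ref{prop:4.3} with $C=2/\eta$.
We call a solution \textit{linear} if it lies on one of the lines
\begin{align}\label{eq:lines}
h_1(n-\alpha)+h_2(m-\beta)=0,
\end{align}
where $\alpha,\beta$ are roots of $P$ and $h_1,h_2$ are integers with $0<\max\{|h_1|,|h_2|\} \leq H$.
These lines form a finite set independent of $x$.

We claim that each of them carries $O(\sqrt{x})$ solutions.
Its integer points, if there are any, have the form $(n_0+e_1t,m_0+e_2t)$ with $t \in \mathbb{Z}$.
If $e_1e_2=0$, then the claim follows from Lemma \ref{lem:2.1}.
Otherwise, write
\begin{align*}
cP(n_0+e_1t)P(m_0+e_2t)=g_0(t)g_1(t)^2,
\end{align*}
where $g_0,g_1 \in \mathbb{Z}[t]$ and $g_0$ has no repeated roots.
At a solution, $g_0(t)$ is a nonzero square.
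This gives the claim directly if $\deg{g_0}=1$, and by Lemma \ref{lem:2.1} if $\deg{g_0} \geq2$.
If $g_0$ is constant, then the affine map $w \mapsto m_0+(e_2/e_1)(w-n_0)$ permutes the roots of $P$.
Since $d \geq2$, this map has finite order, so it is the identity or a reflection.
The line is then $m=n$ or $m+n=m_0+n_0$, and it carries $O(1)$ solutions.
This proves the claim.

It remains to count the solutions which are not linear and have $n \in \mathcal{A} \setminus \mathcal{B}$.
For such a solution, let $j \leq k(n)$ be least with $p_1(n) \cdots p_j(n)>x$, and put
\begin{align*}
q=p_1(n) \cdots p_{j-1}(n),
\qquad p=p_j(n),
\qquad y=x/q.
\end{align*}
Then $qp$ is rough and $q \leq x$.
Since $n \notin \mathcal{B}$, we have in fact $q \leq x^{1-\eta}$, and thus $p>y \geq x^\eta$.
As $qp$ is coprime to $c$, it divides $P(m)$ as well as $P(n)$.
Write $n=r_1+qs_1$ and $m=r_2+qs_2$ with $0 \leq r_1,r_2<q$.
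Then $r_1,r_2$ are roots of $P$ modulo $q$, and $s=(s_1,s_2) \in [0,y]^2$.
We shall show that each triple $(q,r_1,r_2)$ arises from fewer than $d^2\Gamma^2\theta y$ of these solutions.

Let $\ell$ be a prime which is large in terms of $P$ and $c$, and let $\chi$ be the Legendre symbol modulo $\ell$.
Weil's bound states that $|\sum_{u \bmod \ell}\chi(P(u))| \leq (d-1)\sqrt{\ell}$.
The number of pairs $(u_1,u_2)$ modulo $\ell$ with $\chi(cP(u_1)P(u_2))=-1$ is therefore at least
\begin{align*}
\frac{(\ell-d)^2-(d-1)^2\ell}{2} \geq \frac{\ell^2}{3}.
\end{align*}
Fix a product $M$ of distinct primes of this kind with $(2/3)^{\omega(M)} \leq \kappa$.
Since $(q,M)=1$ for large $x$, the points $s$ belonging to a given triple occupy at most $\kappa M^2$ residue classes modulo $M$.

Suppose that a triple arises from at least $d^2\Gamma^2\theta y$ solutions.
A given prime $p$ belongs to at most $\Gamma^2$ of them, because $p \nmid q$ and $p>y$.
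Modulo a prime ideal of $L$ above $p$, we have $n \equiv \alpha$ and $m \equiv \beta$ for some roots $\alpha,\beta$ of $P$.
We can thus select at least $\theta y$ solutions with distinct primes $p$ and the same pair $(\alpha,\beta)$.
Apply Proposition \ref{prop:4.3} to the corresponding points $s$, with denominator $c_0q$ and with $\gamma_1=c_0(\alpha-r_1)$ and $\gamma_2=c_0(\beta-r_2)$.
These numbers and their conjugates are $O(x)$, while $y^C \geq x^2$, so all hypotheses are satisfied.
It follows that one of the selected solutions satisfies \eqref{eq:lines}.
This is impossible, since none of them is linear.

Summing over the triples and using \eqref{eq:rough}, we find that the remaining solutions number $O_\tau(\theta x)$.
Together with \eqref{eq:first}, this shows that the number of all solutions, divided by $x$, has upper limit
\begin{align*}
\ll \left(e^{-1/\tau}+O_\tau(\eta)\right)^{1/2}+O_\tau(\theta).
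\end{align*}
We conclude by letting first $\theta$ and $\eta$, and then $\tau$, tend to zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1.4}]
For nonzero values, $\mathbb{Q}(\sqrt{P(m)})=\mathbb{Q}(\sqrt{P(n)})$ holds if and only if $P(m)P(n)$ is a square.
Apply Theorem \ref{thm:1.2} with $c=1$ to a polynomial $\pm P(t+t_0)$ which is positive on $\mathbb{Z}_{\geq1}$.
It shows that all but $o(x)$ of the integers $n \leq x$ give a field which no other $m \leq x$ gives.
\end{proof}

\section{Proof of Theorem \ref{thm:1.1} and its corollary}\label{sec:6}
For a random variable $X$, write $\|X\|_k=(\mathbb{E}|X|^k)^{1/k}$.
In this section $k \geq2$ is a fixed integer, on which implied constants may depend.
The variables $f(a)$ with $a$ squarefree are orthonormal.
Bonami's inequality \cite{Bonami} implies that
\begin{align}\label{eq:bonami}
\Big\|\sum_{a}b_af(a)\Big\|_k^2 \leq \sum_{a}k^{\omega(a)}b_a^2
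\end{align}
for real numbers $b_a$ supported on finitely many squarefree integers.

Put $w=(\log{x})^{1/3}$ and $z=\exp(\sqrt{\log{x}})$, so that $e^{O(w)}=o(z)$.
With $\mathcal{N}$ as in Theorem \ref{thm:1.1}, we define
\begin{align*}
\mathcal{G}=\left\{n \in \mathcal{N} \cap \mathcal{A} ~\middle|~ \omega(a(n)) \leq w,\ p_1(n)>z\right\}.
\end{align*}
For a set $\mathcal{B}$ of positive integers, we write $X(\mathcal{B})=\sum_{n \in \mathcal{B}}f(a(n))$.
By \eqref{eq:cong}, any value $a>x$ is taken by $a(n)$ for at most $\Gamma^{\omega(a)}$ integers $n \leq x$.
Hence \eqref{eq:bonami} gives
\begin{align}\label{eq:subset}
\|X(\mathcal{B})\|_k^2 \leq \sum_{n \in \mathcal{B}}(k\Gamma)^{\omega(a(n))}
\quad\text{for $\mathcal{B} \subset \mathcal{A}$.}
\end{align}

\begin{lemma}\label{lem:6.1}
We have $|\mathcal{N} \setminus \mathcal{G}|=o(x)$ and $\|X(\mathcal{N} \setminus \mathcal{G})\|_k=o(\sqrt{x})$.
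\end{lemma}

\begin{proof}
By Proposition \ref{prop:3.1}, Lemma \ref{lem:2.1} and \eqref{eq:bonami}, both $|\mathcal{N} \setminus \mathcal{A}|$ and $\|X(\mathcal{N} \setminus \mathcal{A})\|_k^2$ are $O(x^{1-\delta+\epsilon})$.
Now let $\mathcal{B}=(\mathcal{N} \cap \mathcal{A}) \setminus \mathcal{G}$.
The right-hand side of \eqref{eq:subset}, which also bounds $|\mathcal{B}|$, is at most
\begin{align*}
e^{-w}\sum_{n \leq x}(ek\Gamma)^{\omega(P(n))}
+(k\Gamma)^w\,\#\left\{n \in \mathcal{A} ~\middle|~ p_*(n) \leq z\right\}.
\end{align*}
By a theorem of van der Corput \cite{vdC}, any fixed power of the divisor function of $P(n)$ has mean value $(\log{x})^{O(1)}$ over $n \leq x$.
Thus the first term is $o(x)$.
The second term is $O((k\Gamma)^wx/z)=o(x)$, by \eqref{eq:smooth} with $u=\sqrt{\log{x}}$.
\end{proof}

Following Harper \cite{Harper}, we split the sum according to the largest prime factor.
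Let $\mathcal{G}_p$ be the set of $n \in \mathcal{G}$ with $p_1(n)=p$, and put $Y_p=X(\mathcal{G}_p)$.
Then $Y_p$ is the product of $f(p)$ and a function of the values of $f$ at smaller primes.
Hence $(Y_p)$ is a martingale difference sequence with sum $X(\mathcal{G})$.

\begin{lemma}\label{lem:6.2}
We have
\begin{align*}
\sum_{p}\mathbb{E}[Y_p^4]=o(x^2)
\quad\text{and}\quad
\Big\|\sum_{p}Y_p^2-|\mathcal{G}|\Big\|_k=o(x).
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{eq:subset}, we have $\mathbb{E}[Y_p^4] \leq (4\Gamma)^{2w}|\mathcal{G}_p|^2$.
The first assertion follows, since $|\mathcal{G}_p| \ll x/z$ by \eqref{eq:cong} and $\sum_p|\mathcal{G}_p| \leq x$.

Let $\mathcal{P}$ be the set of ordered pairs $(n,m)$ of distinct elements of $\mathcal{G}$ with $p_1(n)=p_1(m)$.
For such a pair, we write $a(n)=gu$ and $a(m)=gv$ with $g=(a(m),a(n))$.
Then $g>z$, and $uv$ is squarefree.
Let $R(u,v)=R(v,u)$ be the number of pairs in $\mathcal{P}$ with given $u$ and $v$, and put $R(c)=\sum_{uv=c}R(u,v)$.
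We have
\begin{align*}
\sum_{p}Y_p^2-|\mathcal{G}|
=\sum_{c \leq x^{\delta/2}}R(c)f(c)+\sum_{c>x^{\delta/2}}R(c)f(c).
\end{align*}
Call the two sums on the right $Q_1$ and $Q_2$.

If a pair $(n,m)$ contributes to $Q_1$, then $m$ is counted by $\nu(n)$.
Hence \eqref{eq:nu} gives
\begin{align}\label{eq:Q1}
|Q_1| \leq \sum_{c \leq x^{\delta/2}}R(c) \ll x.
\end{align}
To estimate a single $R(c)$ with $c \leq x^{\delta/2}$, we may assume by symmetry that $u \geq \sqrt{c}$.
Since $u \mid P(n)$, it follows from \eqref{eq:cong} and \eqref{eq:nu} that
\begin{align*}
R(c) \ll \sum_{\substack{u \mid c \\ u \geq \sqrt{c}}}x\sqrt{\frac{\Gamma^{\omega(u)}}{u}} \ll c^{-1/5}x.
\end{align*}
For each fixed $c$, Theorem \ref{thm:1.2} gives $R(c)=o(x)$.
The two bounds together show that $R(c)=o(x)$ uniformly for $c \leq x^{\delta/2}$.
By \eqref{eq:Q1}, we obtain $\mathbb{E}[Q_1^2]=\sum_{c \leq x^{\delta/2}}R(c)^2=o(x^2)$.
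Using the pointwise bound in \eqref{eq:Q1}, we conclude that $\mathbb{E}|Q_1|^k=o(x^k)$.

We turn to $Q_2$.
If $R(c) \neq 0$, then $\omega(c) \leq 2w$.
By \eqref{eq:bonami}, the Cauchy--Schwarz inequality and symmetry,
\begin{align}\label{eq:Q2}
\|Q_2\|_k^2 \leq 2(2k)^{2w}\sum_{u>x^{\delta/4}}\sum_{v}R(u,v)^2.
\end{align}
The double sum counts the choices of two pairs $(n,m),(n',m') \in \mathcal{P}$ with the same $u$ and $v$.
There are at most $x$ choices for $n$, and at most $2^w$ factorizations $a(n)=gu$.
By \eqref{eq:cong}, there are then at most $\Gamma^w(x/g+1)$ choices for $m$, and at most $\Gamma^w(x/u+1)$ choices for $n'$.
These determine $a(m')=a(m)a(n')/a(n)$, which leaves at most $\Gamma^w$ choices for $m'$.
Since $gu>x^{1+\delta}$, $g>z$ and $u>x^{\delta/4}$, we have
\begin{align*}
\left(\frac{x}{g}+1\right)\left(\frac{x}{u}+1\right)
\leq x^{1-\delta}+\frac{x}{z}+x^{1-\delta/4}+1
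\ll \frac{x}{z}.
\end{align*}
Thus \eqref{eq:Q2} yields $\|Q_2\|_k^2 \leq e^{O(w)}x^2/z=o(x^2)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1.1}]
McLeish's theorem \cite[Theorem 2.3]{McLeish} states that the row sums of a martingale difference array converge in distribution to a standard Gaussian variable under the following conditions.
The largest absolute value in a row is bounded in $L^2$ and tends to $0$ in probability, and the sum of the squares in a row tends to $1$ in probability.
We apply this to $Y_p/\sqrt{|\mathcal{N}|}$.
Since $|\mathcal{N}| \gg x$, Lemma \ref{lem:6.1} gives $|\mathcal{G}| \sim |\mathcal{N}|$, and the conditions follow from Lemma \ref{lem:6.2}.
Hence $X(\mathcal{G})/\sqrt{|\mathcal{N}|}$ is asymptotically standard Gaussian.
By Lemma \ref{lem:6.1}, so is $X(\mathcal{N})/\sqrt{|\mathcal{N}|}$.

Furthermore, Burkholder's inequality \cite{Burkholder} and Lemma \ref{lem:6.2} give
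\begin{align*}
\|X(\mathcal{G})\|_{2k}^2 \ll \Big\|\sum_{p}Y_p^2\Big\|_k \ll x.
\end{align*}
In view of Lemma \ref{lem:6.1}, every moment of $X(\mathcal{N})/\sqrt{|\mathcal{N}|}$ is thus bounded as $x \to\infty$.
All powers of this variable are therefore uniformly integrable, and its moments converge to the Gaussian moments.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1.3}]
The expectation of $f(m)$ is $1$ if $m$ is a square, and $0$ otherwise.
Hence $T_k(x)$ is the $k$th moment of $\sum_{n \leq x}f(P(n))$ for every $k \geq 1$, and the result follows from Theorem \ref{thm:1.1}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BiluLuca}
Yu.~Bilu and F.~Luca, \emph{Diversity in parametric families of number fields}, Number theory---Diophantine problems, uniform distribution and applications, Springer, Cham, 2017, pp.~169--191.

\bibitem{Bonami}
A.~Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann. Inst. Fourier (Grenoble) \textbf{20} (1970), no.~2, 335--402.

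\bibitem{BWX}
R.~de la Bret\`eche, V.~Y. Wang, and M.~W. Xu, \emph{Random multiplicative functions and making squares from polynomial values}, 2026, preprint, \url{https://arxiv.org/abs/2607.06398}.

\bibitem{Burkholder}
D.~L. Burkholder, \emph{Martingale transforms}, Ann. Math. Statist. \textbf{37} (1966), 1494--1504.

\bibitem{ChinisShala}
J.~Chinis and B.~Shala, \emph{Random Chowla's conjecture for Rademacher multiplicative functions}, \url{https://arxiv.org/abs/2409.05952}.

\bibitem{Chowla}
S.~Chowla, \emph{The Riemann hypothesis and Hilbert's tenth problem}, Gordon and Breach, New York, 1965.

\bibitem{vdC}
J.~G. van der Corput, \emph{Une in\'egalit\'e relative au nombre des diviseurs}, Nederl. Akad. Wetensch. Proc. \textbf{42} (1939), 547--553.

\bibitem{CGT}
P.~Cutter, A.~Granville, and T.~J. Tucker, \emph{The number of fields generated by the square root of a given polynomial}, Canad. Math. Bull. \textbf{46} (2003), no.~1, 71--79.

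\bibitem{DZ}
R.~Dvornicich and U.~Zannier, \emph{Fields containing values of algebraic functions}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{21} (1994), no.~3, 421--443.

\bibitem{EGH}
D.~Eisenbud, M.~Green, and J.~Harris, \emph{Cayley--Bacharach theorems and conjectures}, Bull. Amer. Math. Soc. (N.S.) \textbf{33} (1996), no.~3, 295--324.

\bibitem{EP}
Ph.~Ellia and Ch.~Peskine, \emph{Groupes de points de $\mathbf{P}^2$: caract\`ere et position uniforme}, Algebraic geometry (L'Aquila, 1988), Lecture Notes in Math., vol.~1417, Springer, Berlin, 1990, pp.~111--116.

\bibitem{Erdos}
P.~Erd\H{o}s, \emph{On the sum $\sum_{k=1}^{x}d(f(k))$}, J. London Math. Soc. \textbf{27} (1952), 7--15.

\bibitem{ES}
J.-H. Evertse and J.~H. Silverman, \emph{Uniform bounds for the number of solutions to $Y^n=f(X)$}, Math. Proc. Cambridge Philos. Soc. \textbf{100} (1986), no.~2, 237--248.

\bibitem{Feldman}
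N.~I. Fel'dman, \emph{Improved estimate for a linear form of the logarithms of algebraic numbers}, Mat. Sb. (N.S.) \textbf{77} (1968), 423--436.

\bibitem{Harper}
A.~J. Harper, \emph{On the limit distributions of some sums of a random multiplicative function}, J. Reine Angew. Math. \textbf{678} (2013), 95--124.

\bibitem{HB1}
D.~R. Heath-Brown, \emph{Counting rational points on algebraic varieties}, Analytic number theory, Lecture Notes in Math., vol.~1891, Springer, Berlin, 2006, pp.~51--95.

\bibitem{HB2}
D.~R. Heath-Brown, \emph{Square-free values of $n^2+1$}, Acta Arith. \textbf{155} (2012), no.~1, 1--13.

\bibitem{Huxley}
M.~N. Huxley, \emph{A note on polynomial congruences}, Recent progress in analytic number theory, Vol.~1 (Durham, 1979), Academic Press, London, 1981, pp.~193--196.

\bibitem{Jarnik}
V.~Jarn\'ik, \emph{\"Uber die Gitterpunkte auf konvexen Kurven}, Math. Z. \textbf{24} (1926), 500--518.

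\bibitem{KSX}
O.~Klurman, I.~D. Shkredov, and M.~W. Xu, \emph{On the random Chowla conjecture}, Geom. Funct. Anal. \textbf{33} (2023), no.~3, 749--777.

\bibitem{McLeish}
D.~L. McLeish, \emph{Dependent central limit theorems and invariance principles}, Ann. Probab. \textbf{2} (1974), 620--628.

\bibitem{Milnor}
J.~Milnor, \emph{On the Betti numbers of real varieties}, Proc. Amer. Math. Soc. \textbf{15} (1964), 275--280.

\bibitem{Mine}
M.~Mine, \emph{An upper bound for the number of smooth values of a polynomial and its applications}, 2024, arXiv preprint.

\bibitem{Najnudel}
J.~Najnudel, \emph{On consecutive values of random completely multiplicative functions}, Electron. J. Probab. \textbf{25} (2020), Paper No.~59.

\bibitem{OpenAI}
OpenAI, \emph{Squarefree values of quartics and power-free values of polynomials}, 2026, preprint, \url{https://github.com/openai/math}.

\bibitem{Pylaiev}
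I.~Pylaiev, \emph{Random Chowla and Goldbach conjectures}, 2026, preprint, \url{https://arxiv.org/abs/2611.14579}.

\bibitem{Reuss}
T.~Reuss, \emph{Power-free values of polynomials}, Bull. Lond. Math. Soc. \textbf{47} (2015), no.~2, 270--284.

\bibitem{Timofeev}
N.~M. Timofeev, \emph{Polynomials with small prime divisors}, Ta\v{s}kent. Gos. Univ. Nau\v{c}n. Trudy (1977), no.~548, 87--91.

\bibitem{WangXu}
V.~Y. Wang and M.~W. Xu, \emph{Paucity phenomena for polynomial products}, Bull. Lond. Math. Soc. \textbf{56} (2024), no.~8, 2718--2726.

\end{thebibliography}

\end{document}
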